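\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BK}{\mathbb K}
\newcommand{\BP}{\mathbb P}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
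\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\HH}{\mathsf H}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vd}{\mathrm{vd}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sExt}{\mathcal Ext}
\newcommand{\RsHom}{\mathrm R\mathcal Hom}
\newcommand{\Lotimes}{\otimes^{\mathrm L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\title{Singular threefolds in Donaldson--Thomas theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

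\begin{document}

\begin{abstract}
Motivated by questions of Fasola--Monavari on tetrahedron instantons, we construct Donaldson--Thomas theory for singular threefolds. If $Y$ has isolated complete intersection singularities (for instance, if $Y$ is Gorenstein and terminal), we endow its Hilbert schemes of curves and points and its moduli spaces of stable pairs with canonical virtual fundamental classes and virtual structure sheaves, and we prove that they are deformation invariant. We do not assume that $Y$ can be smoothed. The same method produces Gromov--Witten classes in every genus and dimension, and applies to all Gorenstein varieties equipped with compatible local smoothings.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Singular threefolds}
Fasola--Monavari \cite{FM} identified the moduli space of \emph{tetrahedron instantons} \cite{PYZ} with a Quot scheme of points on the singular threefold $\Delta=\{x_1x_2x_3x_4=0\}\subset\BC^4$. Using a quiver model and the work of Oh--Thomas \cite{OT}, they gave it a virtual class of dimension zero, just as if $\Delta$ were smooth. In \cite[Sec.~1.3]{FM} they ask whether such a virtual structure can be obtained from deformation theory and for global threefolds. They also expect it to be deformation invariant and related to degenerations.

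These questions belong to a more basic problem. Outside the logarithmic and orbifold settings, where the moduli problem itself is changed, virtual curve counting requires a smooth target. On a singular threefold, the ideal sheaf $I$ of a subscheme through a singular point usually has infinite projective dimension, so that $\RHom(I,I)$ is unbounded and has no trace map. For stable maps to a hypersurface, the natural obstruction theory has three terms instead of two \cite[Sec.~2]{KaNam}. The lack of a Gromov--Witten theory for the singular varieties of birational geometry is pointed out again in \cite[Sec.~2.2]{HS}.

The usual substitute is to count curves on a smoothing, but a smoothing need not exist. A projective Calabi--Yau threefold with a single node and a projective small resolution already has none \cite{Friedman}. In this article we show that the global obstructions to smoothing play no role in curve counting.

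\subsubsection{The moduli spaces}
We work over $\BC$. Let $Y$ be a quasi-projective Gorenstein scheme of pure dimension $d$, and let $\beta$ be a curve class. We write $M(Y)$ for any of the following spaces:
\begin{itemize}
\item the Hilbert scheme $I_n(Y,\beta)$ of proper subschemes of dimension at most one, where $d=3$ (for $\beta=0$ this is $\Hilb^n(Y)$);
\item the moduli space $P_n(Y,\beta)$ of stable pairs $\OO_Y\to F$, where $d=3$;
\item the stack $\overline M_g(Y,\beta)$ of stable maps, where $\beta\neq0$ and $d$ is arbitrary.
\end{itemize}
The \emph{virtual dimension} is $\vd=-K_Y\cdot\beta$ in the first two cases and $\vd=(d-3)(1-g)-K_Y\cdot\beta$ in the third.

In the first two cases, a \emph{virtual class} means both a virtual fundamental class and a virtual structure sheaf,
\[
[M(Y)]^{\vir}\in A_{\vd}(M(Y)),\qquad \OO^{\vir}_{M(Y)}\in K_0(M(Y)).
\]
For stable maps it means a virtual fundamental class with rational coefficients. Marked points are then added by pulling back along the flat morphism $\overline M_{g,n}(Y,\beta)\to\overline M_g(Y,\beta)$. For smooth $Y$ the virtual classes are those of \cite{BF,LT,Behrend,ThomasDT,MNOP,PT,HT,FG}, and we call them \emph{standard}.

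For a family $\CY\to S$ we write $M(\CY/S)$ for the relative moduli space. In this case we fix the degrees of $\beta$ against a polarisation and the canonical class, rather than $\beta$ itself.

\subsection{Virtual classes}
Our main result is the following.

\begin{theorem}[Theorems \ref{thm:local}, \ref{thm:icis}]\label{thm:A}
Let $Y$ be a quasi-projective variety with isolated local complete intersection singularities. Then $M(Y)$ carries a canonical virtual class, with the following properties.
\begin{enumerate}
\item \emph{Locality.} It is compatible with restriction to open subsets of $Y$, and it is the standard class if $Y$ is smooth.
\item \emph{Specialisation.} If $Y$ is the central fibre of a flat quasi-projective family over a smooth curve, whose other fibres are smooth, then it is the specialisation of the standard class.
\item \emph{Deformation invariance.} Let $\CY\to S$ be a flat projective family of such varieties over a smooth base. Zariski locally on $S$, there is a class on $M(\CY/S)$ whose Gysin restriction to every closed fibre $M(\CY_p)$ is the virtual class.
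\end{enumerate}
\end{theorem}

In (3), all the fibres may be singular and their singularities may vary. By \cite{Reid}, the theorem applies to every Gorenstein terminal threefold.

The invariants are defined as usual. For instance, if $F$ is the universal sheaf, every vector bundle $E$ on $Y$ gives a perfect complex $\mathrm R\pi_*(F\otimes E)$ on $M(Y)$, which can be used as an insertion.

\begin{corollary}[Corollary \ref{cor:numbers}]
The Donaldson--Thomas, stable pair and Gromov--Witten invariants defined by these classes are constant in connected flat projective families of varieties with isolated complete intersection singularities. So are the $K$-theoretic Donaldson--Thomas and stable pair invariants.
\end{corollary}

This also has content for smooth varieties. Two smoothings of $Y$ have the same invariants even if they lie on different components of the deformation space of $Y$. In fact, their virtual classes have the same limit in $A_*(M(Y))$.

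Although $M(Y)$ has no virtual tangent bundle, we also obtain the \emph{twisted} virtual structure sheaf $\widehat\OO^{\vir}$ and the virtual Witten genus (Section \ref{sec:twisted}). Thus the cohomological, $K$-theoretic and elliptic invariants considered in \cite{FM} all have counterparts for $Y$.

\subsubsection{Non-isolated singularities}
Theorem \ref{thm:A} is deduced from a statement which allows singular loci of any dimension. A \emph{local smoothing} of $Y$ is an open cover together with formal smoothings of its members which are locally isomorphic on the overlaps (Definition \ref{def:local}). No isomorphisms are chosen, and no cocycle condition is imposed.

\begin{theorem}[Theorem \ref{thm:local}]\label{thm:B}
Every local smoothing $\cD$ of a quasi-projective Gorenstein scheme $Y$ determines a virtual class on $M(Y)$. It satisfies (1), and it satisfies (2) when $\cD$ is induced by the family in question.
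\end{theorem}

This covers Gorenstein varieties with isolated smoothable singularities. It also covers $d$-semistable normal crossing varieties, which in dimension three are locally modelled on $\Delta$, and which need not be smoothable \cite{PP}.

\subsubsection{Strategy of the proof}
The obstructions to gluing local smoothings lie in the second cohomology of coherent sheaves. They therefore vanish on the formal neighbourhood of any curve $C\subset Y$. So we may smooth $Y$ near $C$, at the price of a smoothing which depends on $C$.

To organise this dependence, we take an affine scheme $Z$ smooth over $M(Y)$, embed it in an affine space $J$, and smooth the completion of $Y\times J$ along the universal curve over $Z$. The curves in this formal family are parametrised by a complete ring $B$, which contains the smoothing parameter $t$. We prove that $B[1/t]$ has a perfect obstruction theory. The ambient space is neither proper nor algebraic, so the usual argument through moduli of complexes and Serre duality is not available. We replace it by the Hilbert--Burch theorem at the generic points of the curve.

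Specialising to $t=0$ and restricting to $Z$ gives a class on $Z$. Any two choices of smoothing are joined by an $\BA^1$-family, by the same vanishing of $H^2$. Hence the class is well defined, and it descends to $M(Y)$ by Jouanolou's trick. For isolated complete intersection singularities, all local smoothings come from arcs in a single smooth versal base, and this makes the class canonical.

\subsection{Relation to earlier work}
Once a global smoothing is given, specialising its virtual class is classical \cite[Sec.~20.3]{Fulton}. Normal crossing and log smooth targets are treated through expanded or logarithmic moduli spaces in \cite{Li,GS,LW,MR}. Nodal threefolds have symplectic smoothings \cite{STY}, whose Gromov--Witten invariants can be studied by surgery \cite{LR}. This gives neither algebraic cycles on $M(Y)$ nor a sheaf theory. Divisors in Calabi--Yau fourfolds appear in \cite{Park,FM}, and virtual cycles attached to three-term complexes in \cite{DG}. To our knowledge, Theorem \ref{thm:A} is new already for nodal threefolds, in Donaldson--Thomas theory, in stable pair theory and in Gromov--Witten theory of positive genus.

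Two ideas come from Pardon's proof of the MNOP conjecture \cite{Pardon}: deforming only a neighbourhood of a curve, and letting the deformation depend on the curve by passing to a graph. He uses them to achieve transversality on complex manifolds, whereas we use an algebraic version to remove singularities. The closest algebraic precedent is the work of Gholampour \cite{Gholampour}. He combines affine bundles with Siebert's formula \cite{Siebert} to count sheaves on singular divisors in smooth surfaces and Fano threefolds.

We do not compute the resulting partition functions. In particular, the degree zero formula and the MNOP and DT/PT correspondences, which can now be stated for non-smoothable $Y$, are not proved here. Nor do we compare our classes with the logarithmic ones, or with the equivariant classes on the Quot schemes of \cite{FM}.

\section{Moduli of curves on formal smoothings}

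We write $\HH(-)$ for the Chow groups or for the Grothendieck group of coherent sheaves, and we treat the two together. For stable maps, $\HH$ means Chow groups with rational coefficients. If $\sigma$ is a section of a vector bundle, for example a tuple of functions, then $\sigma^!$ denotes the refined Gysin map to its zero locus.

\subsection{Virtual fundamental classes}\label{sec:vfc}
Let $Z$ be an affine scheme of finite type. A \emph{formal neighbourhood} of $Z$ is a Noetherian $\BC$-algebra $B$ which is complete with respect to an ideal $\fb$, with $B/\fb=\OO(Z)$. It admits \emph{presentations} $B=P/\fj$, where $P$ is the completion of a smooth affine variety $\CA$ along a closed embedding $Z\subset\CA$.

We use intersection theory over the regular base $\Spec P$, as in \cite[Sec.~20.1]{Fulton} and \cite[Chow Homology]{Stacks}. Cycles on open subsets of $\Spec B$ are graded by the dimension of their closures. All maximal ideals of $P$ have height $\dim\CA$, so this amounts to grading by codimension in $\Spec P$. Flat maps between such rings, although not of finite type, induce pullbacks which commute with normal cones and Gysin maps.

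\begin{definition}
Let $\delta\in B$. A class $\tau\in K^0(B_\delta)$ is \emph{admissible} if there are a presentation, a finite projective $B_\delta$-module $\CG$ and a surjection $\CG\to(\fj/\fj^2)_\delta$ such that $\tau=[T_\CA]-[\CG^\vee]$. The normal cone $\mathsf C$ of $\Spec B_\delta$ in $\Spec P$ then embeds in the vector bundle $\CG^\vee$, and we set
\[
[B_\delta,\tau]=0^!_{\CG^\vee}[\mathsf C]\in\HH(\Spec B_\delta).
\]
In Chow theory this class has dimension $\rk\tau$.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $\tau\in K^0(B_\delta)$ be admissible.
\begin{enumerate}
\item[(i)] The class $[B_\delta,\tau]$ depends only on $B$, $\delta$ and $\tau$.
\item[(ii)] Let $B'$ be the completion of $B[y_1,\dots,y_k]$ along a closed subscheme $Z'\subset Z\times\BA^k$. Then $\tau+k$ is admissible on $B'_\delta$, and $[B'_\delta,\tau+k]$ is the flat pullback of $[B_\delta,\tau]$.
\item[(iii)] Let $\Omega$ be a finite projective $B$-module, let $\sigma\colon\Omega\to\fb$ be linear, and let $B'=B/\sigma(\Omega)$. Then $\tau-[\Omega^\vee]$ is admissible on $B'_\delta$, and $[B'_\delta,\tau-[\Omega^\vee]]=\sigma^![B_\delta,\tau]$.
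\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a presentation. In Chow theory, the class is the component of dimension $\rk\tau$ of $c(\CG^\vee)\cap s(\mathsf C)$. In $K$-theory, the graded Koszul complex shows that the series $\Lambda_{-z}(\CG)\cdot\sum_kz^k[\fj^k/\fj^{k+1}]$ is a polynomial in $z$, whose value at $z=1$ is the class. These are the formulae of Siebert \cite{Siebert} and Thomas \cite{ThomasK}, and both depend on $\CG$ only through $[\CG]$.

Two presentations $P_1,P_2$ are dominated by the completion $P_3$ of $\CA_1\times\CA_2$. As $\CA_2$ is smooth, the map $\OO(\CA_2)\to B$ lifts to $P_1$. This identifies $P_3$ with the completed symmetric algebra of $\Omega_{\CA_2}\otimes P_1$, in such a way that $\fj_3$ is generated by $\fj_1$ and $\Omega_{\CA_2}$. Passing from $P_1$ to $P_3$ therefore multiplies both $\mathsf C$ and $\CG^\vee$ by $T_{\CA_2}$, which does not change the class.

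(ii) Use the completion of $\CA\times\BA^k$ along $Z'$, which is flat over $P$.

(iii) Lift $\sigma$ to a map $\widetilde\Omega\to P$, with $\widetilde\Omega$ finite projective. Its graph gives an embedding $f$ of $\Spec B$ in the total space $E$ of $\widetilde\Omega^\vee$. Over $B_\delta$, its normal cone is $\mathsf C\times\Omega^\vee\subset\CG^\vee\oplus\Omega^\vee$. Let $f^!$ be the associated virtual pullback, namely specialisation to the normal cone followed by $0^!$. Then $f^![E]=[B_\delta,\tau]$. The preimage of the zero section is $\Spec B'$, and $f^![\Spec P]=[B'_\delta,\tau-[\Omega^\vee]]$.

It remains to recall that $f^!$ commutes with the Gysin map of the zero section of $E$; see \cite{Manolache,Qu}. The proof is that of \cite[Thm.~6.4]{Fulton}, and it is valid over $\Spec P$.
\end{proof}

A \emph{model} of $Z$ is a formal neighbourhood $B$, together with $t\in\fb$ and an admissible class $\tau\in K^0(B_t)$, such that $i\colon Z\to\Spec B/t$ is a regular embedding. Extend $[B_t,\tau]$ to a class $\alpha\in\HH(\Spec B)$ and put
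\begin{equation}\label{eq:bracket}
\langle B,\tau\rangle=i^!\,t^!\alpha\in\HH(Z).
\end{equation}
This is independent of $\alpha$, because $t^!$ kills the classes pushed forward from $\Spec B/t$. Since Gysin maps commute and are functorial, Lemma \ref{lem:basic} has the following consequence.

\begin{corollary}\label{cor:model}
Let $(B,\tau)$ be a model of $Z$.
\begin{enumerate}
\item[(a)] In the situation of Lemma \ref{lem:basic}(ii), suppose that $Z'\subset Z\times\BA^k$ is a regular embedding. Then $B'$ is a model of $Z'$, and $\langle B',\tau+k\rangle$ is the lci pullback of $\langle B,\tau\rangle$ along $Z'\to Z$.
\item[(b)] In the situation of Lemma \ref{lem:basic}(iii), suppose that $\sigma$ is a regular section on $\Spec B/t$ and that $Z\to\Spec B'/t$ is a regular embedding. Then $\langle B',\tau-[\Omega^\vee]\rangle=\langle B,\tau\rangle$.
\end{enumerate}
\end{corollary}

Perfect obstruction theories give admissible classes, by the next lemma. Thanks to Lemma \ref{lem:basic}(i), we shall only need their existence, and no compatibilities between them.

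\begin{lemma}\label{lem:criterion}
Let $L=[L^{-1}\to L^0]$ be a complex of finite modules over a Noetherian ring, with $L^0$ projective. Let $\BT$ be a perfect complex of amplitude $[0,1]$, and let $\varphi\colon\BT^\vee\to L$ be a morphism. Suppose that, for the residue field $k$ of every maximal ideal, the induced map $\Ext^i(L,k)\to H^i(\BT\Lotimes k)$ is bijective for $i=0$ and injective for $i=1$. Then $L^{-1}$ is a quotient of a finite projective module $\CG$ with $[\CG]=[L^0]-[\BT^\vee]$.
\end{lemma}

\begin{proof}
Represent $\varphi$ by a chain map from a complex $[E^{-1}\to E^0]$ of finite projective modules. By the hypothesis and Nakayama's lemma, the cone of $\varphi$ has no cohomology in degrees $0$ and $-1$. In other words, the sequence
\[
E^{-1}\to E^0\oplus L^{-1}\to L^0\to0
\]
is exact. Splitting the last map gives a surjection $E^{-1}\oplus L^0\to E^0\oplus L^{-1}$. Let $\CG$ be the kernel of its first component.
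\end{proof}

A \emph{chart} of $M=M(\CY/S)$ is a smooth morphism $Z\to M$ of pure relative dimension, with $Z$ an affine scheme. The fibre product of two charts is a chart, since the diagonal of $M$ is affine.

\begin{lemma}\label{lem:descent}
In Chow theory, fix a degree. There is a chart $Z_0\to M$ such that the pullback $\HH(M')\to\HH(M'\times_MZ_0)$ is bijective, in the corresponding degree, whenever $M'\to M$ is an immersion or a chart. Consequently, a collection of classes $c_Z\in\HH(Z)$ in the corresponding degrees, one for each chart and compatible with smooth pullback, comes from a unique class in $\HH(M)$.
\end{lemma}

\begin{proof}
Hilbert schemes and moduli spaces of stable pairs are quasi-projective. For them, take $Z_0$ to be an affine scheme which is a torsor under a vector bundle on $M$ \cite{Jouanolou}, and use homotopy invariance.

The stack of stable maps has the form $[Q/G]$, for a linearised action of a reductive group on a quasi-projective scheme \cite[App.~A]{GP}. Let $U$ be an open subset of a representation of $G$ on which $G$ acts freely, with quasi-projective quotient and with complement of large codimension. Then $(Q\times U)/G$ is a quasi-projective scheme, and it computes the Chow groups of $M$ in a range of degrees which grows with this codimension \cite{EG}. The same holds after base change to $M'$. Apply the first construction to this scheme.

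For the last claim, let $c$ be the class which pulls back to $c_{Z_0}$. For any chart $Z$, the classes $c|_Z$ and $c_Z$ agree on $Z\times_MZ_0$, hence on $Z$.
\end{proof}

\subsection{Local smoothings}\label{sec:local}
We work over a base, in order to prove deformation invariance later. Let $S$ be a smooth connected affine variety, and let $Y\to S$ be flat and quasi-projective, with Gorenstein fibres of pure dimension $d$. Put
\[
\Lambda=\OO(S)[\![t_1,\dots,t_m]\!],\qquad (t)=(t_1,\dots,t_m).
\]
A \emph{deformation} of an open set $U\subset Y$ is a flat $(t)$-adic formal scheme over $\Lambda$, whose reduction modulo $(t)$ is identified with $U$. Isomorphisms of deformations are the identity on $U$.

An \emph{arc} is a homomorphism of $\BC$-algebras $\gamma\colon\Lambda\to\BC[\![u]\!]$ which maps $(t)$ into $(u)$. Its \emph{centre} is the point of $S$ obtained by setting $u=0$.

\begin{definition}\label{def:local}
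A \emph{local deformation} $\cD$ of $Y$ over $\Lambda$ is an open cover $Y=\bigcup U_i$, together with deformations $\CU_i$ of the $U_i$, such that $\CU_i$ and $\CU_j$ are locally isomorphic on $U_i\cap U_j$.

If $\Lambda=\BC[\![t]\!]$, we call $\cD$ a \emph{local smoothing} when the rings $\widehat\OO_{\CU_i,y}[1/t]$ are regular for all closed points $y$.

In general, an arc $\gamma$ with centre $p$ pulls $\cD$ back to a local deformation $\gamma^*\cD$ of $Y_p$ over $\BC[\![u]\!]$. Given $0\neq\delta\in(t)$, we say that $\cD$ is \emph{smooth off $\delta$} if $\gamma^*\cD$ is a local smoothing whenever $\gamma(\delta)\neq0$.
\end{definition}

A local smoothing is smooth off $t$, because we are in characteristic zero.

\begin{example}
A global smoothing is a local smoothing. If $Y$ has isolated singularities, choose for each of them a formal smoothing of an affine neighbourhood containing no other singular point. Together with the trivial deformation of the smooth locus, these form a local smoothing, since deformations of smooth affine schemes are trivial.

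A $d$-semistable normal crossing variety admits a log structure which is log smooth over the standard log point \cite{KN}. Its affine open subsets have log smooth liftings to $\BC[\![t]\!]$, unique up to isomorphism \cite[Prop.~3.14]{Kato}. These are given \'etale locally by $x_1\cdots x_k=t$, so they form a local smoothing.
\end{example}

\subsection{Smoothing along a family of curves}\label{sec:thick}
Fix a local deformation $\cD$, a chart $Z\to M(Y/S)$ and a closed embedding of $Z$ in an affine space $J$. Let
\[
\CC\subset Y\times_SZ\subset Y\times J
\]
be the scheme-theoretic support of the universal sheaf, or the scheme-theoretic image of the universal map. Let $\widehat Y$ be the completion of $Y\times J$ along $\CC$.

Let $R$ be the completion of $S\times J\times\BA^m$ along $Z\times\{0\}$, where $\BA^m$ has coordinates $t_1,\dots,t_m$. It is a $\Lambda$-algebra. We write $T_R$ for the class of the tangent bundle of $S\times J\times\BA^m$.

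\begin{definition}
A \emph{thickening} is a formal scheme $\fY$ over $\Spf R$, whose reduction modulo $(t)$ is identified with $\widehat Y$, and which is locally isomorphic to the completions of the $\CU_i\times J$ along $\CC$, compatibly with this identification.
\end{definition}

A thickening is Noetherian and flat over $R$, and its underlying space is $\CC$.

\begin{prop}\label{prop:thick}
Thickenings exist. Any two of them are the fibres over $0$ and $1$ of a thickening for the chart $Z\times\BA^1\subset J\times\BA^1$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:H2}
H^2(\widehat Y,\mathcal F)=0\quad\text{for every coherent sheaf }\mathcal F.
\end{equation}
The scheme $\CC$ is proper over the affine scheme $Z$, with fibres of dimension at most one. So $H^2$ vanishes for coherent sheaves on $\CC$, and hence on its infinitesimal neighbourhoods. If $\fc$ is the ideal of $\CC$, it follows that $H^2(\mathcal F/\fc^k\mathcal F)=0$ and that the maps $H^1(\mathcal F/\fc^{k+1}\mathcal F)\to H^1(\mathcal F/\fc^k\mathcal F)$ are onto. The Mittag-Leffler criterion gives \eqref{eq:H2}.

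Cover $\CC$ by finitely many affine open sets $W_a$, each carrying one of the local models $\fY_a$. Let $\fg_n$ be the coherent sheaf of continuous $R$-derivations of $\OO_{\fY_a}$ with values in $(t)^n\OO_{\fY_a}$. For $n\geq1$, the exponential identifies $\fg_n$ with the sheaf $G_n$ of automorphisms of $\fY_a$ which are the identity modulo $(t)^n$. The group $G_1$ is complete for this filtration, and $G_n/G_{n+1}=\fg_n/\fg_{n+1}$ is central in $G_1/G_{n+1}$. By centrality, any two local isomorphisms between $\fY_a$ and $\fY_b$ induce the same map on these quotients. The quotients therefore glue to a coherent sheaf $\CQ_n$ on $\widehat Y$.

The models $\fY_a$ and $\fY_b$ are locally isomorphic on the affine set $W_a\cap W_b$. Choose isomorphisms on a finite affine cover of this set. Since $H^1(W_a\cap W_b,\CQ_n)=0$, we can correct them successively by sections of $G_1,G_2,\dots$, so that in the limit they glue to an isomorphism $g_{ab}$ on $W_a\cap W_b$. We take $g_{ba}=g_{ab}^{-1}$.

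Suppose that all the products $g_{ab}g_{bc}g_{ca}$ lie in $G_n$. Their classes form a \v Cech $2$-cocycle with values in $\CQ_n$, which is a coboundary by \eqref{eq:H2}. After correcting the $g_{ab}$ by sections of $G_n$, the products lie in $G_{n+1}$. These corrections converge to gluing data for a thickening.

Now take two thickenings. By the argument above, each is isomorphic to $\fY_a$ on $W_a$. So they are given by gluing data $g_{ab}$ and $g_{ab}\exp(\xi_{ab})$, with $\xi_{ab}\in\fg_1$. Let $\lambda$ be the coordinate of $\BA^1$, and consider the isomorphisms $g_{ab}\exp(\lambda\xi_{ab})$ between the models $\fY_a\times\BA^1$.

Their triple products are the identity at $\lambda=0$ and at $\lambda=1$. The sheaves $\OO/(t)^n$ of these models are flat over $\BC[\lambda]$. Hence the triple products lie in $\exp(\lambda(\lambda-1)\fg_1)$, where $\fg_n$ now refers to $\fY_a\times\BA^1$. The graded pieces of the filtration $\lambda(\lambda-1)\fg_n$ are isomorphic to those of $\fg_n$. We may therefore repeat the correction process with the groups $\exp(\lambda(\lambda-1)\fg_n)$. This does not change the fibres over $0$ and $1$.
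\end{proof}

\subsection{The moduli space}\label{sec:moduli}
Fix a thickening $\fY$. Consider the formal neighbourhoods $\widetilde B$ of $Z$ which are $R$-algebras, compatibly with the maps to $\OO(Z)$. Let $\mathrm{Def}(\widetilde B)$ be the set of isomorphism classes of flat extensions of the universal family over $Z$ to a family in $\fY\times_{\Spf R}\Spf\widetilde B$.

\begin{prop}\label{prop:B}
The functor $\mathrm{Def}$ is represented by a formal neighbourhood $B$ of $Z$. The ring $B/(t)$ is the completion of $M(Y/S)\times J$ along $Z$, and $i\colon Z\to\Spec B/(t)$ is a regular embedding.
\end{prop}

\begin{proof}
Let $\fc\subset\OO_\fY$ be the ideal of $\CC$, and let $\CC_k$ be the scheme defined by $\fc^k$. It is proper over $R$. It is even projective, since an ample line bundle on $\CC$ lifts to $\CC_k$ by the vanishing of $H^2$. The relative moduli space of $\CC_k$ over $R$ is thus a scheme or a Deligne--Mumford stack of finite type over $R$. It receives an unramified morphism from $Z$. Let $\Spec B_k$ be the infinitesimal neighbourhood of order $k-1$ of this morphism.

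Suppose that $\widetilde\fb^k=0$. The ideal $\fc$ annihilates the universal sheaf over $Z$, or the structure sheaf of the universal curve. Hence $\fc^k$ annihilates every extension to $\widetilde B$, and such an extension is a family in $\CC_k$. It follows that $B_k$ represents $\mathrm{Def}$ on these rings. In particular $B_{k+1}/\fb^k=B_k$.

By \cite[$0_{\mathrm I}$, 7.2.7--8]{EGA}, the ring $B=\varprojlim B_k$ is Noetherian and $B/\fb^k=B_k$. It represents $\mathrm{Def}$, because a family over $\widetilde B$ is the same as a compatible system of families over the rings $\widetilde B/\widetilde\fb^k$.

Modulo $(t)$, we are deforming curves in $Y\times J$, which gives the description of $B/(t)$. Finally, $Z\to M(Y/S)\times J$ is an unramified morphism between spaces which are smooth over $M(Y/S)$. So it is \'etale locally a regular embedding.
\end{proof}

The representability statement does not use the smoothness of $Z\to M(Y/S)$, nor the value of $d$. We shall also apply it to families of embedded curves in $Y\times\BP^r$.

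\section{The virtual class}

Until the end of Section \ref{sec:maps}, we assume that $\cD$ is smooth off $\delta$, and we keep the notation of Sections \ref{sec:thick} and \ref{sec:moduli}.

\subsection{The generic fibre}\label{sec:generic}
Here $B$ parametrises subschemes or stable pairs. Let $s\colon\OO_\fX\to F$ be the universal pair on
\[
\fX=\fY\times_{\Spf R}\Spf B,
\]
and let $I=[\OO_\fX\to F]$, placed in degrees $0$ and $1$. Both $\OO_\fX$ and $F$ are flat over $B$. We write $X$ for the ringed space $(\fX,\OO_\fX[1/\delta])$, and we put $V=\BC[\![u]\!]$ and $\BK=\BC(\!(u)\!)$.

\begin{lemma}\label{lem:points}
The residue field of every maximal ideal of $B_\delta$ is isomorphic to $\BK$, in such a way that $B\to\BK$ factors through a finite continuous homomorphism $B\to V$.

Let $\Spf C\subset\fX$ be an affine open subset. Every maximal ideal of $C_\delta$ lies over a maximal ideal of $B_\delta$. Each ring $C_\BK=C\otimes_B\BK$ is regular, and its maximal ideals have height $d$. Consequently, $F$ and $I$ are perfect on $X$.
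\end{lemma}

\begin{proof}
Let $\mathfrak p\subset B$ be a prime such that $(B/\mathfrak p)_\delta$ is a field. By the Artin--Tate theorem \cite[$0_{\mathrm{IV}}$, 16.3.3]{EGA}, the ring $B/\mathfrak p$ is semilocal of dimension at most one. It is not a field, since $\delta\in\fb$. Its quotient by $\fb$ is semilocal and of finite type over $\BC$, hence Artinian. So $B/\mathfrak p$ is a complete local domain of dimension one with residue field $\BC$. Its normalisation is $V$.

The same argument applies to $C$. A maximal ideal of $C_\delta$ thus gives a continuous map $B\to\BC[\![u']\!]$ sending $\delta$ to a non-zero non-unit. Such a map is finite, so it defines a maximal ideal of $B_\delta$.

Let $\gamma$ be the arc $\Lambda\to B\to V$. The element $u$ lies in the Jacobson radical of $C_V=C\otimes_BV$, and the completions of $C_V$ at its maximal ideals are complete local rings of $\gamma^*\cD$. They are Gorenstein of dimension $d+1$, and they are regular away from $u=0$ because $\gamma(\delta)\neq0$. This proves the claims about $C_\BK$. Finally, since $F$ and $C$ are flat over $B$, the projective dimension of $F$ at a maximal ideal of $C_\delta$ can be computed on $C_\BK$, so it is at most $d$.
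\end{proof}

Let $W\subset\fX$ be the formal subscheme defined by $\Ann F$. Since $\fc F\subset\fb F$, a power of $\fc$ is contained in $\Ann F+\fb\OO_\fX$. Hence $W$ is a proper $\fb$-adic formal scheme over $B$, with fibres of dimension at most one. As above, an ample line bundle lifts to $W$. So $W$ is the completion of a projective $B$-scheme. Grothendieck's existence and comparison theorems \cite[III, 4.1.5, 5.1.4, 5.4.5]{EGA} now give the following.
\begin{itemize}
\item[$(*)$] The cohomology of a coherent sheaf on $\fX$ annihilated by $\Ann F$ is finite over $B$, vanishes in degrees at least two, and commutes with flat continuous base change of $B$.
\end{itemize}
This applies to $\sExt^i(I,F\otimes_BN)$ and $\sExt^i(F,\OO\otimes_BN)$, for every finite $B$-module $N$. Moreover, the underlying space of $X$ is Noetherian of finite dimension, so $\RG(X,-)$ commutes with derived tensor products over $B_\delta$.

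Since $R\to\OO(Z)$ is onto, we can choose a presentation $B=R[\![x_1,\dots,x_a]\!]/\fj$. Put
\[
L=[\fj/\fj^2\xrightarrow{\ d\ }B^a],
\]
in degrees $-1$ and $0$. For a finite $B$-module $N$, the group $\Ext^0(L,N)$ consists of the $R$-derivations $B\to N$, and $\Ext^1(L,N)$ classifies the square-zero $R$-extensions $\widetilde B$ of $B$ by $N$.

We recall Illusie's deformation theory of a morphism of modules, which is valid on any ringed space \cite[III.2.1, IV.3.2]{Illusie}; see also \cite{Gillam}. The transitivity triangle of the graded algebras $\OO_\fY\oplus\OO_\fY\to\OO_\fX\oplus\OO_\fX\to\OO_\fX\oplus F$ gives, in degree one, the \emph{reduced Atiyah class} $I\to F\Lotimes\mathbb L_{\fX/\fY}$. Composing it with the natural map $\mathbb L_{\fX/\fY}\to\OO_\fX\otimes_BL$, we obtain
\[
\kappa\colon I\to F\otimes_BL,\qquad \kappa_i\colon\Ext^i_B(L,N)\to\Ext^i_\fX(I,F\otimes_BN).
\]
The class $\kappa_1(\widetilde B)$ is the obstruction to extending $(F,s)$ flatly over $\widetilde B$, and it is compatible with localisation. When it vanishes, the extensions form a torsor under $\Ext^0(I,F\otimes N)$. For $\widetilde B=B\oplus N$, the extension pulled back along $1+\theta$ differs from the trivial one by $\kappa_0(\theta)$.

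By Proposition \ref{prop:B}, extensions of $(F,s)$ correspond to sections of $\widetilde B\to B$. Therefore
\begin{equation}\label{eq:kappa}
\kappa_0\text{ is bijective and }\kappa_1\text{ is injective.}
\end{equation}
After inverting $\delta$, we view $\kappa$ as an element of $H^0(X,\RsHom(I,F)\Lotimes_{B_\delta}L_\delta)$.

\subsection{Ideal sheaves and stable pairs}
Let $d=3$. The complex $I$ is perfect of rank one on $X$, so we may form the traceless complexes
\[
\CT=\RsHom_X(I,I)_0[1],\qquad\BT=\RG(X,\CT).
\]

\begin{prop}\label{prop:sheaves}
The complex $\BT$ is perfect of amplitude $[0,1]$ over $B_\delta$. If $T^{\vir}=[\BT]$, then $T^{\vir}+T_R$ is admissible.
\end{prop}

\begin{proof}
Apply the octahedral axiom to $\OO\to\RsHom(I,I)\to\RsHom(I,\OO)$. This gives an exact triangle on $X$,
\begin{equation}\label{eq:triangle}
\RsHom(F,\OO)[1]\xrightarrow{\ \rho\ }\RsHom(I,F)\longrightarrow\CT,
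\end{equation}
where the composite of $\rho$ with $\RsHom(I,\OO)\to\RsHom(F,\OO)[1]$ is induced by $s$. By $(*)$, the bounded complex $\BT$ has finite cohomology. The image of $\kappa$ is a class $\varphi\in H^0(\BT\Lotimes L_\delta)$.

We verify the hypotheses of Lemma \ref{lem:criterion}. Fix $B\to V\subset\BK$ as in Lemma \ref{lem:points}. In the first two steps, all sheaves and complexes are restricted to $X\otimes\BK$.

\emph{Step 1: local algebra.} Let $\Spf C\subset\fX$ be affine. On $\Spec C_\BK$, the module $F$ has codimension at least two and $\coker s$ has finite length. For stable pairs, $F$ is moreover Cohen--Macaulay of codimension two. These properties are inherited from the fibre at $u=0$, because $u$ is a non-zero-divisor on $C_V$ and on $F_V$, and lies in the Jacobson radical.

It follows that $\Ext^i(F,C_\BK)=0$ for $i<2$, and that $\Ext^{-1}(I,F)=\Hom(\coker s,F)=0$. The complex $I$ has a projective resolution of length at most two. At primes of height at most two, it is an ideal of projective dimension at most one. Locally on the support of $F$, choose a regular sequence $h_1,h_2$ annihilating $F$. Then $\Ext^2(F,C_\BK)=\Hom(F,C_\BK/(h_1,h_2))$, so all the associated primes of this module have height two.

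At a prime $\fq$ of height two, $\rho$ induces the natural map
\[
\Ext^2(F_\fq,\OO_\fq)=\Ext^1(I_\fq,\OO_\fq)\longrightarrow\Ext^1(I_\fq,F_\fq)=\Ext^1(I_\fq,\OO_\fq)\otimes F_\fq.
\]
This map is bijective, since $I_\fq$ annihilates the source. Hence $\rho\colon\sExt^2(F,\OO)\to\sExt^1(I,F)$ is injective. As $\Ext^2(F,\OO)=H^0(\sExt^2(F,\OO))$, the composite
\begin{equation}\label{eq:detect}
\Ext^2(F,\OO)\xrightarrow{\ \rho\ }\Ext^1(I,F)\xrightarrow{\ \mathrm{res}\ }\prod_{C,\,\fq}\Ext^1(I_\fq,F_\fq)
\end{equation}
is injective too. Here the product runs over all affine open subsets and all primes of height two.

\emph{Step 2: the amplitude.} By Step 1 and \eqref{eq:triangle}, the complex $\CT$ has cohomology sheaves only in degrees $0$ and $1$. The first is $\sHom(I,F)$, which has no $H^2$ by $(*)$. The second is given on each affine open subset by a $C_\BK$-module of finite length. Each maximal ideal of $C_\BK$ specialises to a single closed point of $\Spf C$, by the proof of Lemma \ref{lem:points}. So this sheaf has finite support, and no higher cohomology.

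Thus $H^i(\BT\Lotimes\BK)=0$ for $i\neq0,1$. This holds at every maximal ideal, so $\BT$ is perfect of amplitude $[0,1]$. Moreover, \eqref{eq:triangle} and the injectivity of $\rho$ give $H^0(\BT\Lotimes\BK)=\Hom(I,F)$, and an exact sequence
\[
0\to\Ext^2(F,\OO)\xrightarrow{\ \rho\ }\Ext^1(I,F)\to H^1(\BT\Lotimes\BK).
\]

\emph{Step 3: the obstructions.} Take $N=V$ in \eqref{eq:kappa} and invert $\delta$. It remains to prove that the image of $\kappa_1$ meets the image of $\rho$ only in zero. By \eqref{eq:detect}, it is enough to show that $\mathrm{res}\circ\kappa_1=0$.

Let $\widetilde B$ be an extension of $B$ by $V$, and let $\widetilde C$ be the corresponding extension of $C$. View a height two prime $\fq$ of $C_\BK$ as a prime of $C$ and of $\widetilde C$. We may assume that $F_\fq\neq0$. By Nakayama's lemma, $F_\fq$ is a quotient of $C_\fq$. It is flat over $B$, and its fibre has codimension two and projective dimension two. So it has projective dimension two over $C_\fq$.

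By the Hilbert--Burch theorem, $F_\fq$ is resolved by a complex
\[
0\to C_\fq^{k}\to C_\fq^{k+1}\to C_\fq,
\]
in which the second map consists of the signed maximal minors of the first. Any lift of the first matrix to $\widetilde C_\fq$ defines a lift of this complex. Its cokernel is a flat extension of the quotient $F_\fq$. So the obstruction vanishes at $\fq$.

Lemma \ref{lem:criterion} now applies to $\varphi$, and proves the proposition.
\end{proof}

\subsection{Stable maps}\label{sec:maps}
Now let $B$ parametrise stable maps $f\colon\Sigma\to\fY$. Over $Z$, choose a closed embedding $\iota$ of the universal curve in $\BP^r\times Z$, such that $H^1(\iota^*\OO(1))=0$ on all fibres. Then $(f,\iota)$ is a family of embedded curves in $Y\times\BP^r$. Let $B'$ be the ring of its deformations in $\fY\times\BP^r$, given by Proposition \ref{prop:B}.

Such a deformation consists of a deformation of the stable map and an extension of $\iota$. Since $H^1(\iota^*T_{\BP^r})=0$, the map $B\to B'$ is formally smooth. Choosing an extension of $\iota$ over $B$, we obtain
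\begin{equation}\label{eq:sym}
B'\cong\widehat{\Sym}_B\,\Omega,\qquad\Omega^\vee=H^0(\Sigma,\iota^*T_{\BP^r}).
\end{equation}

\begin{prop}\label{prop:maps}
After inverting $\delta$, the embedding $(f,\iota)$ is regular. Let $\CN$ be its normal bundle. Then $\RG(\CN)$ is perfect, and the class
\[
T^{\vir}=[\RG(\CN)]-[\RG(\iota^*T_{\BP^r})]\in K^0(B_\delta)
\]
does not depend on $\iota$. The class $T^{\vir}+T_R$ is admissible.
\end{prop}

\begin{proof}
Apply Section \ref{sec:generic} to $Y\times\BP^r$, to $B'$ and to $F=\OO_\Sigma$. Each ring $C_\BK$ is regular, and its quotient by $I$ is a local complete intersection, because $\Sigma$ is nodal. Hence $I$ is locally generated by a regular sequence of length $d+r-1$ on $C_\BK$. By flatness, the same holds on $C_\delta$.

It follows that on $X$ we have $\sExt^i(I,F)=\Lambda^{i+1}\CN$ for $i\geq0$, and these sheaves are flat over $B'_\delta$. By $(*)$, the complex $\BT=\RG(X,\CN)$ is perfect of amplitude $[0,1]$.

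Let $\CQ=\tau_{\geq1}\RsHom(I,F)$. The image of $\kappa$ in $H^0(X,\CQ\Lotimes L_\delta)$ is determined by its image under the injection
\[
H^0(X,\CQ\Lotimes L_\delta)\hookrightarrow H^0(X,\Lambda^2\CN\otimes\fj/\fj^2).
\]
There it is the local obstruction to extending $\Sigma$ over $R[\![x]\!]/\fj^2$. This vanishes, since regular sequences lift. So $\kappa$ comes from a class $\varphi\in H^0(\BT\Lotimes L_\delta)$.

At every maximal ideal, $\varphi$ induces $\kappa_0$ on $\Ext^0$, and $\kappa_1$ factors through the map which it induces on $\Ext^1$. By \eqref{eq:kappa} and Lemma \ref{lem:criterion}, the class $[\BT]+T_R$ is admissible on $B'_\delta$. By \eqref{eq:sym} and Lemma \ref{lem:basic}(iii), the class $T^{\vir}+T_R$ is admissible on $B_\delta$.

For two choices $\iota_1$ and $\iota_2$, the normal bundle of $(f,\iota_1,\iota_2)$ is an extension of that of $(f,\iota_1)$ by $\iota_2^*T_{\BP^{r_2}}$, and symmetrically. This proves the independence of $\iota$.
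\end{proof}

In all three theories we now set $\tau=T^{\vir}+T_R$. We show in Proposition \ref{prop:rank} that $\rk T^{\vir}=\vd$.

The class $T^{\vir}$ is compatible with surjective base change of $B$, since $\RG(X,-)$ commutes with tensor products. It is compatible with flat continuous base change by $(*)$, together with \eqref{eq:triangle} in the case of sheaves. These are the only base changes used below.

\subsection{Construction of the class}
Let $S$ be a point, let $\cD$ be a local smoothing, and take $\delta=t$. By Propositions \ref{prop:B}, \ref{prop:sheaves} and \ref{prop:maps}, the pair $(B,\tau)$ is a model of $Z$. Suppose that the chart has relative dimension $e$. Then $\rk\tau=\vd+\dim J+1$, and $i$ has codimension $\dim J-e$. So the class $\langle B,\tau\rangle$ of \eqref{eq:bracket} has dimension $\vd+e$.

\begin{theorem}\label{thm:local}
There is a unique class $[M(Y)]^{\vir}_{\cD}\in\HH(M(Y))$, of dimension $\vd$ in Chow theory, whose pullback to every chart $Z$ is $\langle B,\tau\rangle$, for every embedding $Z\subset J$ and every thickening. It depends only on the local isomorphism class of $\cD$, and it has the properties stated in Theorem \ref{thm:B}.
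\end{theorem}

\begin{proof}
\emph{Independence of the thickening.} Join two thickenings as in Proposition \ref{prop:thick}, and let $B_\lambda$ be the resulting model of $Z\times\BA^1$. For $c=0,1$, the model attached to the fibre over $c$ is obtained by completing $B_\lambda$ along $Z\times\{c\}$ and dividing by $\lambda-c$. This element is a non-zero-divisor modulo $t$, by Proposition \ref{prop:B}. By Corollary \ref{cor:model}, the two classes are the restrictions of $\langle B_\lambda,\tau\rangle\in\HH(Z\times\BA^1)$ to $\lambda=0$ and to $\lambda=1$. They agree by homotopy invariance.

\emph{Change of chart.} Let $Z'\to Z$ be a smooth morphism of charts, and let $Z\subset J$ and $Z'\subset J'$ be embeddings. Embed $Z'$ in $J\times J'$. If $\fY$ is a thickening for $Z$, then the completion of $\fY\times J'$ along the universal curve is a thickening for $Z'$. Its ring is the completion of $B\otimes\OO(J')$ along $Z'$. By Corollary \ref{cor:model}(a), the class of $Z'\subset J\times J'$ is the pullback of the class of $Z\subset J$.

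Taking $Z'=Z$ and exchanging the roles of $J$ and $J'$, we see that the class does not depend on the embedding. The general case shows that it is compatible with smooth pullback. Lemma \ref{lem:descent} now gives $[M(Y)]^{\vir}_{\cD}$.

The notion of thickening depends only on the local isomorphism class of $\cD$, so the same is true of the virtual class. If $Y'\subset Y$ is open, a chart of $M(Y')$ is a chart of $M(Y)$ with the same thickenings. This proves compatibility with restriction.

\emph{Specialisation.} Let $\CY\to T$ be a smoothing of $Y$ over a smooth affine curve. After shrinking $T$, let $t$ be an \'etale coordinate which vanishes only at the central point. Choose a chart $\CZ\to M(\CY/T)$ as in Lemma \ref{lem:descent}, and let $Z$ be its central fibre. As a thickening, take the completion of $\CY\times J$. Then $B$ is the completion of $M(\CY/T)\times J$ along $Z$, and $T^{\vir}$ is the pullback of the standard relative virtual tangent class.

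Let $B'$ be the completion of $\CZ\times J$ along the graph of $Z\subset J$. It is formally smooth over $B$. So $B'\cong\widehat{\Sym}_B\,\Omega$, where $\Omega$ is the pullback of the relative cotangent bundle of the chart.

On the affine scheme $\CZ\smallsetminus Z$, take the sum of the standard obstruction theory, the relative cotangent bundle of the chart, and $\Omega_T$. This is a perfect obstruction theory, and its virtual class is the pullback of the standard one. Extend this class to a class $\zeta$ on $\CZ$.

By Lemma \ref{lem:criterion} and flat base change of normal cones, the pullback of $\zeta\times[J]$ to $\Spec B'$ extends $[B'_t,\tau']$. Here $\tau'$ is an admissible class whose restriction to $B_t$ is $\tau+[\Omega^\vee]$. Corollary \ref{cor:model}(b) gives
\[
\langle B,\tau\rangle=\langle B',\tau'\rangle=t^!\zeta,
\]
where the second equality holds because the graph is a section of $Z\times J\to Z$. The right hand side is the pullback to $Z$ of the specialised standard class. Since pullback to $Z$ is injective, the specialisation property follows.

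Finally, if $Y$ is smooth, then $\cD$ is locally trivial. Applying the specialisation property to $Y\times\BA^1$, we recover the standard class.
\end{proof}

\subsection{Deformation invariance}
Both the independence of the local smoothing and the deformation invariance will follow from the next statement.

\begin{prop}\label{prop:arcs}
Let $\cD$ be a local deformation of $Y\to S$ over $\Lambda$ which is smooth off $\delta$. There is a class $\xi\in\HH(M(Y/S))$ such that
\[
p^!\xi=[M(Y_p)]^{\vir}_{\gamma^*\cD}
\]
for every arc $\gamma$ with $\gamma(\delta)\neq0$, where $p$ is the centre of $\gamma$.
\end{prop}

\begin{proof}
Choose a chart $Z$ as in Lemma \ref{lem:descent}, an embedding $Z\subset J$ and a thickening. Extend $[B_\delta,\tau]$ to a class $\alpha\in\HH(\Spec B)$. Define $\xi$ by
\[
\xi|_Z=i^!\,(t_1,\dots,t_m)^!\alpha.
\]

Fix $\gamma$. Let $w$ be the tuple formed by local coordinates of $S$ at $p$ and by $t_1,\dots,t_m$. Let $B_1$ be the completion of $B[u]$ along $Z_p\times\{0\}$, and let $\alpha_1$ be the flat pullback of $\alpha$ to $B_1$. Pulling back the thickening along $\gamma$ gives a thickening for $\gamma^*\cD$ and the chart $Z_p\subset J$. Its ring is
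\[
B_\gamma=B_1/(w-\gamma(w)).
\]
In $B_\gamma$, the element $\delta$ is a unit times a positive power of $u$. By Lemma \ref{lem:basic}(ii) and (iii), the class $(w-\gamma(w))^!\alpha_1$ therefore extends the virtual class of $B_\gamma[1/u]$.

Let $i_p$ be the embedding of $Z_p$ in $\Spec B_\gamma/u$. It is the base change of $i$, and it is regular of the same codimension. Gysin maps commute, and $\gamma(w)$ vanishes at $u=0$. Hence
\[
\langle B_\gamma,\tau\rangle=i_p^!\,u^!\,(w-\gamma(w))^!\alpha_1=i_p^!\,w^!\,u^!\alpha_1=p^!(\xi|_Z).
\]
We conclude by the injectivity of pullback to $Z_p$.
\end{proof}

\begin{theorem}\label{thm:icis}
Let $Y$ have isolated local complete intersection singularities. Then $Y$ has a local smoothing, and $[M(Y)]^{\vir}_{\cD}$ does not depend on the choice of $\cD$. The resulting class satisfies property (3) of Theorem \ref{thm:A}.
\end{theorem}

\begin{proof}
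Let $Y\to S$ be as in Section \ref{sec:local}, and suppose that its fibres have isolated complete intersection singularities. Assume either that $S$ is a point or that $Y\to S$ is projective. In both cases, the singular locus of $Y/S$ is finite over $S$. Fix $p_0\in S$.

Choose an affine neighbourhood of the singular points of $Y_{p_0}$, and embed it in $\BA^{d+c}\times S$. Its conormal bundle is free near this finite set. So, after shrinking $S$, there is an affine open set $U\subset Y$ which contains the singular locus of $Y/S$, and which is cut out of an affine open set $\CA\subset\BA^{d+c}\times S$ by a regular sequence $h=(h_1,\dots,h_c)$.

Choose $g_2,\dots,g_m\in\OO(\CA)^c$ which include the standard basis vectors, and which span the finite-dimensional space $T^1(U_{p_0})$ of first order deformations. Let $\CU$ be the $(t)$-adic completion of
\begin{equation}\label{eq:versal}
\{h=t_2g_2+\dots+t_mg_m\}\subset\CA\times\BA^m.
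\end{equation}
The variable $t_1$ does not appear in the equations. Together with the trivial deformation of the smooth locus of $Y/S$, this defines a local deformation $\cD$.

The Jacobian subscheme of $\CU$ is finite over $S$ modulo $(t)$. Its coordinate ring is therefore a finite $\Lambda$-module. Let $\mathfrak d\subset\Lambda$ be its zeroth Fitting ideal. By the Jacobian criterion, $\gamma^*\cD$ is a local smoothing if and only if $\gamma(\mathfrak d)\neq0$.

The variety \eqref{eq:versal} is smooth, because the $g_k$ include the standard basis. By generic smoothness, it is smooth over a dense open subset of $S\times\BA^m$. Hence a general arc gives a local smoothing, and $\mathfrak d\neq0$. Thus $\cD$ is smooth off every non-zero $\delta\in t_1\mathfrak d$.

Suppose first that $S$ is a point. The base $\Lambda$ is formally smooth and the Kodaira--Spencer map is onto, so $\CU$ is versal at all the singular points simultaneously. Any two local smoothings of $Y$ are therefore locally isomorphic to $\gamma_1^*\cD$ and $\gamma_2^*\cD$, for some arcs $\gamma_1$ and $\gamma_2$. We may assume that $\gamma_1(t_1)=\gamma_2(t_1)=u$. The ideal $t_1\mathfrak d$ is contained in neither of the primes $\ker\gamma_1$ and $\ker\gamma_2$, so it contains an element $\delta$ outside both. By Proposition \ref{prop:arcs}, both virtual classes are equal to $\xi$.

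For general $S$, choose any non-zero $\delta\in t_1\mathfrak d$. Every closed point $p\in S$ is the centre of an arc with $\gamma(\delta)\neq0$. By Proposition \ref{prop:arcs} and the first part, $p^!\xi$ is the virtual class of $M(Y_p)$ for all $p$.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\begin{corollary}\label{cor:numbers}
Let $\CY\to S$ be a flat projective family of varieties with isolated complete intersection singularities, over a connected scheme of finite type. Let $\eta$ be a cohomology class and $E$ a perfect complex on $M(\CY/S)$. Then the numbers
\[
\int_{[M(\CY_p)]^{\vir}}\eta\qquad\text{and, for sheaves,}\qquad\chi\big(M(\CY_p),\OO^{\vir}\otimes E\big)
\]
do not depend on the closed point $p$.
\end{corollary}

\begin{proof}
Any two closed points are joined by a chain of images of smooth connected curves. So we may assume that $S$ is a smooth curve, and we may work locally on $S$. Apply $\eta$ or $E$ to the class in Theorem \ref{thm:A}(3), and push the result forward to $S$. The claim follows because proper pushforward commutes with $p^!$.
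\end{proof}

\subsection{Twisted classes}\label{sec:twisted}
The class $T^{\vir}$ lives on the generic fibre, and it need not extend to $t=0$. Nevertheless, its characteristic classes can be inserted before specialising. Let $\Phi$ be an operation which commutes with pullback, and which sends $K^0$ to $K^0$ or to operational Chow classes. Replace $[B_\delta,\tau]$ everywhere by $\Phi(T^{\vir})\cdot[B_\delta,\tau]$.

All the maps in Lemma \ref{lem:basic} commute with this multiplication, and $T^{\vir}$ is compatible with all the base changes that we used. So the proofs of Theorems \ref{thm:local} and \ref{thm:icis} apply without change.

The square root of a line bundle exists in $K^0[\frac12]$, by the binomial series \cite[Sec.~5.1]{OT}. Taking $\Phi(T)=(\det T)^{-1/2}$, we obtain for ideal sheaves and stable pairs a canonical, deformation invariant class
\[
\widehat\OO^{\vir}_{M(Y)}\in K_0\big(M(Y),\BZ[\tfrac12]\big).
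\]
It extends the twisted virtual structure sheaf of Nekrasov--Okounkov \cite{NO} to the threefolds of Theorem \ref{thm:A}. Multiplying $\Phi$ by $\bigotimes_{k\geq1}\Sym^\bullet_{z^k}T$, where $z$ is the elliptic parameter, gives the virtual Witten genus in the sense of \cite{FM}.

\begin{example}
Let $Y$ be a threefold as in Theorem \ref{thm:A}, and consider $\Hilb^1(Y)=Y$. Then $\Spf B=\fY$, which is a local complete intersection over $R$. Let $T\in K^0(B)$ be its relative tangent class. On the generic fibre, $T$ is a vector bundle of rank three, and the Koszul resolution in \eqref{eq:triangle} gives $T^{\vir}=T-\Lambda^2T$. As $B_t$ is regular, its virtual class is $c_3(\Lambda^2T)=-c_3(T\otimes\det T^\vee)$. The last expression makes sense on all of $\Spec B$, so
\[
[\Hilb^1(Y)]^{\vir}=-c_3(T_Y\otimes K_Y)\cap[Y],
\]
where $T_Y$ is the class of the tangent complex. This is the linear term of the degree zero formula of \cite{MNOP}, whether or not $Y$ is smoothable.
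\end{example}

\appendix
\section{The virtual dimension}

The rank of $T^{\vir}$ cannot be read off from the central fibre, where $\RHom(F,F)$ is unbounded. We compute it here.

\begin{prop}\label{prop:rank}
In Propositions \ref{prop:sheaves} and \ref{prop:maps}, we have $\rk T^{\vir}=\vd$.
\end{prop}

\begin{proof}
Fix $B\to V$ as in Lemma \ref{lem:points}, and base change to $V$. For stable maps, let $F$ be the structure sheaf of the graph. Let $F_0=F/uF$. It is a sheaf with proper support on a Gorenstein scheme $Y_0$, which is $Y_p$ or $Y_p\times\BP^r$.

By $(*)$, the complex $\RHom(F,\OO)$ has finite cohomology over $V$. Its derived reduction modulo $u$ is the bounded complex $\RHom_{Y_0}(F_0,\OO)$. So it is perfect over $V$, and its Euler characteristic is the same on both fibres. Write $\chi$ for the Euler characteristic over $\BK$. Serre duality on $Y_0$ gives
\begin{equation}\label{eq:serre}
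\chi(F,\OO)=(-1)^{\dim Y_0}\,\chi(Y_0,F_0\otimes K_{Y_0}).
\end{equation}

\emph{Stable maps.} Over $\BK$, we have $\RsHom(F,\OO)=\det\CN[-(d+r-1)]$. By the existence theorem, $\CN$ is a vector bundle on a projective nodal curve of genus $g$ over $\BK$. Equation \eqref{eq:serre} then says that $\deg\CN=-K_{Y_0}\cdot\Sigma+2g-2$. By Riemann--Roch,
\[
\chi(\CN)=-K_{Y_0}\cdot\Sigma+(d+r-3)(1-g).
\]
Subtracting $\chi(\iota^*T_{\BP^r})=-K_{\BP^r}\cdot\Sigma+r(1-g)$ gives $\vd$.

\emph{Sheaves.} By \eqref{eq:triangle} and \eqref{eq:serre},
\[
\rk\BT=\chi(F)-\chi(F,F)+\chi(F,\OO)=-K_Y\cdot\beta-\chi(F,F).
\]
We must show that $\chi(F,F)=0$. Let $j\colon W\to\fX\otimes_BV$ be the formal subscheme defined by $\Ann F$. It is the completion of a projective $V$-scheme, whose generic fibre $W_\BK$ has dimension at most one.

The complex $\tau_{\geq-3}\mathrm Lj^*F$ has bounded coherent cohomology, so it is algebraisable. It agrees with $\mathrm Lj^*F$ after inverting $u$. It therefore defines a perfect complex $G$ of rank zero on $W_\BK$. By adjunction and Riemann--Roch,
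\[
\chi(F,F)=\chi(W_\BK,G^\vee\Lotimes F)=-\deg\big(c_1(G)\cap[F]\big),
\]
where $[F]$ is the one-dimensional cycle of $F$.

On each affine open subset, $F$ is a module of codimension at least two over the regular ring $C_\BK$. Its determinant \cite{KM} is canonically trivial away from its support, and this trivialisation extends uniquely, by normality. These trivialisations are compatible with restriction. They thus define a nowhere vanishing section of $\det\mathrm Lj^*F$ on the ringed space $(W,\OO_W[1/u])$. By the comparison theorem, this section trivialises $\det G$ on $W_\BK$. Hence $c_1(G)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Behrend} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).
\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem{DG} E.~Dominguez and A.~Gholampour, \emph{Virtual cycles of 3-term complexes and the Hilbert schemes of surfaces}, arXiv:2606.29542.
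\bibitem{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem{FG} B.~Fantechi and L.~G\"ottsche, \emph{Riemann--Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).
\bibitem{FM} N.~Fasola and S.~Monavari, \emph{Tetrahedron instantons in Donaldson--Thomas theory}, Adv. Math. (2025).
\bibitem{Friedman} R.~Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. 274 (1986).
\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{Gholampour} A.~Gholampour, \emph{Counting stable sheaves on singular curves and surfaces}, arXiv:1909.09284.
\bibitem{Gillam} W.~D.~Gillam, \emph{Deformation of quotients on a product}, arXiv:1103.5482.
\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem{GS} M.~Gross and B.~Siebert, \emph{Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. 26 (2013).
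\bibitem{EGA} A.~Grothendieck and J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique I, III, IV}, Publ. Math. IH\'ES 4, 11, 20 (1960--1964).
\bibitem{HS} Y.~He and A.~Sheshmani, \emph{Toric Landau--Ginzburg models in threefold divisorial contractions}, arXiv:2605.20126.
\bibitem{HT} D.~Huybrechts and R.~P.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).
\bibitem{Illusie} L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.
\bibitem{Jouanolou} J.-P.~Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in Lecture Notes in Math. 341, Springer, 1973.
\bibitem{Kato} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem{KaNam} S.~Katz and S.~Nam, \emph{Local Gromov--Witten invariants of some simple normal crossing surfaces}, arXiv:2209.13031.
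\bibitem{KN} Y.~Kawamata and Y.~Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. 118 (1994).
\bibitem{KM} F.~Knudsen and D.~Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).
\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).
\bibitem{Li} J.~Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).
\bibitem{LT} J.~Li and G.~Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of algebraic varieties}, J. Amer. Math. Soc. 11 (1998).
\bibitem{LW} J.~Li and B.~Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).
\bibitem{Manolache} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
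\bibitem{MNOP} D.~Maulik, N.~Nekrasov, A.~Okounkov and R.~Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory I, II}, Compos. Math. 142 (2006).
\bibitem{MR} D.~Maulik and D.~Ranganathan, \emph{Logarithmic Donaldson--Thomas theory}, Forum Math. Pi 12 (2024).
\bibitem{NO} N.~Nekrasov and A.~Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. 3 (2016).
\bibitem{OT} J.~Oh and R.~P.~Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. 172 (2023).
\bibitem{PT} R.~Pandharipande and R.~P.~Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).
\bibitem{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.
\bibitem{Park} H.~Park, \emph{Virtual pullbacks in Donaldson--Thomas theory of Calabi--Yau 4-folds}, arXiv:2110.03631.
\bibitem{PP} U.~Persson and H.~Pinkham, \emph{Some examples of nonsmoothable varieties with normal crossings}, Duke Math. J. 50 (1983).
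\bibitem{PYZ} E.~Pomoni, W.~Yan and X.~Zhang, \emph{Tetrahedron instantons}, Comm. Math. Phys. 393 (2022).
\bibitem{Qu} F.~Qu, \emph{Virtual pullbacks in $K$-theory}, Ann. Inst. Fourier 68 (2018).
\bibitem{Reid} M.~Reid, \emph{Minimal models of canonical 3-folds}, Adv. Stud. Pure Math. 1 (1983).
\bibitem{Siebert} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\bibitem{STY} I.~Smith, R.~P.~Thomas and S.-T.~Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. 62 (2002).
\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem{ThomasDT} R.~P.~Thomas, \emph{A holomorphic Casson invariant for Calabi--Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. 54 (2000).
\bibitem{ThomasK} R.~P.~Thomas, \emph{A $K$-theoretic Fulton class}, in Facets of algebraic geometry II, Cambridge Univ. Press, 2022.
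\end{thebibliography}

\end{document}
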